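\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Mp}{\mathcal M_+}
\newcommand{\A}{\mathcal A}
\newcommand{\Pp}{\mathcal P}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Global Existence, Uniqueness and Stability for Patlak-Keller-Segel in $\R^2$ with Arbitrary Measure-valued Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the parabolic-elliptic Patlak-Keller-Segel (PKS) system in the plane is globally well-posed in the cone of finite non-negative measures. Every such measure, whatever its mass and its atoms, is the initial value of exactly one weak solution in the sense of Poupaud and Dolbeault-Schmeiser, and this solution depends continuously on the data in the narrow topology. In particular, the continuation past blow-up is unique. This removes from the theorem of Bedrossian and Masmoudi \cite{BM} the bound $8\pi$ on the atoms, the restriction to short times, and the a priori integrability of the solution. We also show that the point dynamics derived formally by Dolbeault and Schmeiser hold outside a finite set of times, and that particle approximations with any vanishing cut-off converge for all masses and all times.
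\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the global Cauchy problem, with a finite non-negative measure as initial data, for the parabolic-elliptic Patlak-Keller-Segel (PKS) system in the plane:
\begin{equation}\label{PKS}
\partial_t u+\nabla\cdot(uv)=\Delta u,\qquad v=K*u,\qquad K(x)=-\frac{x}{2\pi|x|^2}.
\end{equation}
Here $u$ is a density of cells which diffuse and move along the gradient $v=\nabla c$ of a chemical signal satisfying $-\Delta c=u$.

The scaling $u\mapsto r^2u(r^2t,rx)$ preserves both \eqref{PKS} and the total mass, so finite measures form a critical class. Integrable data give a global smooth solution exactly when the mass is at most $8\pi$ \cite{BDP,Wei}. Otherwise the solution blows up and develops atoms of mass at least $8\pi$ \cite{Suzuki,CLW}. We call such atoms \emph{heavy}. Any theory which goes past blow-up must accept heavy atoms in the data.

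For data without heavy atoms, Bedrossian and Masmoudi \cite{BM} proved local existence and uniqueness of \emph{mild} solutions, which by definition satisfy $\norm{u(t)}_{4/3}\lesssim t^{-1/4}$. The case of small atoms is due to Biler \cite{Biler}, and a shorter existence proof was given in \cite{BZ}. Uniqueness is also known among free energy solutions \cite{EM}. The long-time dynamics of mild solutions have recently been studied in detail in \cite{BC1,BC2}. These results all assume some integrability of the solution, and they all stop at the first blow-up time.

Much less is known about weak solutions. Poupaud \cite{Poupaud} gave a meaning to the nonlinear term in the presence of atoms by means of a defect measure. Dolbeault and Schmeiser \cite{DS} obtained global solutions of this kind as subsequential limits of a regularized problem, and derived equations for the atoms under the assumption that the solution is a smooth density plus smoothly varying point masses. The decomposition into finitely many atoms and a regular part was proved for limits of two other regularizations in \cite{LSV}, and for limits of smooth solutions in \cite{CLW}. To our knowledge, the uniqueness of weak solutions has remained open. Its absence is the obstacle to propagation of chaos beyond blow-up in \cite{HS}. Even for mass at most $8\pi$, it is the reason why the particle limit of Tardy \cite{Tardy} holds only along subsequences. Whether a continuation can be selected at all is raised as an open question in \cite{BM}.

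We prove that the weak formulation itself selects a unique solution, for all data and all times. Compared with \cite{BM}, there are three new difficulties.
\begin{itemize}
\item[(a)] A weak solution has no a priori integrability, and the defect measure is an additional unknown.
\item[(b)] A heavy atom might conceivably split or evaporate. At mass exactly $8\pi$, diffusion and attraction cancel at leading order, and the surrounding mass exerts a strain which is critical for the scaling.
\item[(c)] Two solutions may carry atoms with different positions and masses, so their difference is not small in any of the usual critical norms.
\end{itemize}
For (a) we localize the Gaussian monotonicity formula of Wei \cite{Wei}, and then identify the defect with a two-particle moment, a type of functional used for other purposes in \cite{FT}. For (b) we prove a monotonicity formula for a localized mass, maximized over its center. The bump function in it appears in the blow-up criteria of \cite{BCKZ}; the new point is that optimal centering makes the formula valid down to the mass $8\pi$. For (c) we compare the solutions in frames which move with the atoms, and we replace the contraction argument of \cite{BM} by a rescaling argument in the manner of \cite{Simon}. Apart from standard linear theory, the only results we import are those of Proposition \ref{prop:BM}, which concern a single atom of mass below $8\pi$.

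\subsection{Results}
Let $\Mp$ be the set of finite non-negative Borel measures on $\R^2$ with the narrow topology, that is, in duality with bounded continuous functions. As in \cite{SS,Poupaud}, we symmetrize the nonlinear term. For $\phi\in C^2$ put
\[
k_\phi(x,y)=-\frac{(\nabla\phi(x)-\nabla\phi(y))\cdot(x-y)}{|x-y|^2}\quad(x\ne y),\qquad
k_\phi(x,x)=\max_{|\xi|\le1}\big(-\nabla^2\phi(x)\xi\cdot\xi\big).
\]
This function is upper semicontinuous, non-negative on the diagonal, and bounded by $\norm{\nabla^2\phi}_\infty$.

\begin{definition}[Weak solution]\label{def:weak}
A curve $(u_t)\in C([0,T);\Mp)$ is a \emph{weak solution} of \eqref{PKS} if, for all $\phi\in C_c^\infty(\R^2)$ and $0\le s\le t<T$,
\begin{equation}\label{weak}
\pair{u_t-u_s,\phi}\le\int_s^t\Big(\pair{u_\tau,\Delta\phi}+\frac1{4\pi}\iint k_\phi\,du_\tau du_\tau\Big)d\tau .
\end{equation}
\end{definition}

\begin{remark}\label{rmk:Poupaud}
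The solutions of \cite{Poupaud,DS}, which we call \emph{Poupaud solutions}, are those for which
\begin{equation}\label{Poupaud}
\frac{d}{dt}\pair{u_t,\phi}=\pair{u_t,\Delta\phi}+\frac1{4\pi}\iint_{x\neq y}k_\phi\,du_tdu_t-\frac1{4\pi}\int\nabla^2\phi:d\nu_t
\end{equation}
for some measures $\nu_t$ with values in the non-negative symmetric matrices such that $\operatorname{tr}\nu_t\le\sum_a u_t(\{a\})^2\delta_a$. They clearly satisfy \eqref{weak}. The weak solutions of \cite{FT,Tardy} are the case $\nu=0$. This case includes the \emph{mild solutions} of \cite{BM}, which are the solutions of the Duhamel equation for \eqref{PKS} with $\sup_{0<t\le T}t^{1/4}\norm{u_t}_{4/3}<\infty$. We use the inequality \eqref{weak} because it passes directly to weak limits.
\end{remark}

\begin{theorem}\label{thm:main}
For every $\mu\in\Mp$ there is a weak solution $u$ on $[0,\infty)$ with $u_0=\mu$, and any weak solution on an interval $[0,T)$ with initial data $\mu$ coincides with $u$. For each $t>0$,
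\begin{equation}\label{decomp}
u_t=f(t,x)\,dx+\sum_j m_j\delta_{X_j},\qquad m_j\ge8\pi,
\end{equation}
where the sum is finite and $f(t,\cdot)$ is smooth away from the points $X_j$. Moreover, $u$ is a Poupaud solution, with $\nu_t=4\pi\,\mathrm{Id}\sum_jm_j\delta_{X_j}$.
\end{theorem}

The next theorem gives stability with respect to the data and to the kernel. Let $\theta_n:[0,\infty)\to[0,1]$ be Borel functions which tend to $1$ uniformly on $[r,\infty)$ for each $r>0$. Assume that each kernel $K_n(x)=\theta_n(|x|)K(x)$, with $K_n(0)=0$, is bounded. Radial mollifications of $K$ are of this form.

\begin{theorem}\label{thm:stab}
Let $u$ be the weak solution with data $\mu$ of mass $M$, and let $T<\infty$.
\begin{itemize}
\item[(i)] If $u^n$ are weak solutions and $u_0^n\to\mu$ in $\Mp$, then $u^n\to u$ in $C([0,T];\Mp)$.
\item[(ii)] The same holds if $u^n\in C([0,T];\Mp)$ are distributional solutions of \eqref{PKS} with $K$ replaced by $K_n$.
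\item[(iii)] Let $W^1,\dots,W^n$ be independent planar Brownian motions, and let
\[
dY^i=\frac Mn\sum_{j=1}^nK_n(Y^i-Y^j)\,dt+\sqrt2\,dW^i,\qquad u^n_t=\frac Mn\sum_{i=1}^n\delta_{Y^i_t}.
\]
If $u^n_0\to\mu$ in probability, then $u^n\to u$ in probability in $C([0,T];\Mp)$.
\end{itemize}
\end{theorem}

No relation between $n$ and the size of the cut-off is needed in (iii). Without cut-off, Theorem \ref{thm:main} also turns the subsequential convergence of \cite{Tardy} for $M\le8\pi$ into convergence of the whole sequence. Finally, we describe the solution.

\begin{theorem}\label{thm:structure}
Let $u$ be the weak solution with data $\mu$ of mass $M$.
\begin{itemize}
\item[(i)] $u$ is a mild solution on $[0,T]$ if and only if $\mu$ has no heavy atom and $u_t$ has no atom for $0<t\le T$. A local mild solution exists if and only if $\mu$ has no heavy atom.
\item[(ii)] If $u_s(\{z\})\ge8\pi$, there is a continuous curve $X:[s,\infty)\to\R^2$ with $X(s)=z$ along which $u_t(\{X(t)\})$ is non-decreasing.
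\item[(iii)] There is a set $\mathcal S\subset(0,\infty)$ of at most $C(M)$ times with the following property. On each component of $(0,\infty)\setminus\mathcal S$ the number of atoms is constant, $f$ is continuous in $(t,x)$, the functions $m_j,X_j$ are $C^1$, and
\begin{equation}\label{ODE}
\dot m_j=m_jf(t,X_j),\qquad \dot X_j=(K*f)(t,X_j)+\sum_{i\ne j}m_iK(X_j-X_i).
\end{equation}
\item[(iv)] If $M>8\pi$, then for all large $t$ there is exactly one atom. Its mass is at least $\int(1-2|x|^2/t)_+^2\,d\mu$, and hence tends to $M$.
\end{itemize}
\end{theorem}

\begin{remark}
The bound on $\operatorname{tr}\nu$ cannot be dropped. Without it, the constant curve $\alpha\delta_0$ with $\nu=4\pi\alpha\,\mathrm{Id}\,\delta_0$ would be a second solution for $0<\alpha<8\pi$. Also, the continuity in total variation proved in \cite{BM} does not extend to heavy atoms: two heavy atoms move by \eqref{ODE} with $f=0$, at speeds which depend on their masses. We do not obtain a rate in Theorem \ref{thm:stab}.
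\end{remark}

\begin{remark}
Regularizations which change the flux or the diffusion at high density can lead to other limits \cite{Velazquez,LSV}. They are not covered by Theorem \ref{thm:stab}, and we make no claim about them.
\end{remark}

\subsubsection*{Notation and Conventions}
Throughout, $M$ bounds the total mass, and the constants in $\lesssim$ and $O(\cdot)$ may depend on $M$. Balls $B_r(x)$ are open, and $B_r=B_r(0)$. We fix a radial $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{3/4}$. The closure of $C_c^\infty$ in the $C^2$ norm is $C_0^2$. Vague convergence means convergence against $C_c$. A solution is \emph{classical} in a region if it is smooth in $x$ and $C^1$ in $t$ there, and solves the equation pointwise.

\section{Preliminaries}
Applying \eqref{weak} to $\pm\phi$ gives
\begin{equation}\label{Lip}
|\pair{u_t-u_s,\phi}|\lesssim\norm{\nabla^2\phi}_\infty|t-s|.
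\end{equation}
Taking $\phi=\chi(\cdot/L)$ with $L\to\infty$ shows that mass is conserved. By approximation, \eqref{weak} extends to $C_0^2$, and \eqref{Lip} extends to compactly supported $C^{1,1}$ functions. Since $C_0^2$ is separable, there is a set of times of full measure at which
\[
\ell_t(\phi):=\frac d{dt}\pair{u_t,\phi}
\]
exists for all $\phi\in C_0^2$ and obeys the differential form of \eqref{weak}. The chain rule allows test functions which are $C^1$ in time with values in $C_0^2$. Weak solutions are invariant under translations and under the scaling.

If $\nabla\phi(x)=-A(x)x$ with $A$ scalar, then for $x\ne y$
\begin{equation}\label{radial}
k_\phi(x,y)=\frac{A(x)+A(y)}2+\frac{A(x)-A(y)}2\cdot\frac{|x|^2-|y|^2}{|x-y|^2}.
\end{equation}
We will use the classical bounds
\begin{equation}\label{vel}
\norm{K*f}_\infty\lesssim\norm f_1^{1/2}\norm f_\infty^{1/2},\qquad\norm{K*f}_4\lesssim\norm f_{4/3}.
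\end{equation}
A weak solution with $\norm{u_t}_\infty\le C/t$ is mild. Indeed, the nonlinear term can then be desymmetrized, $\norm{uv}_1\le Ct^{-1/2}$, and testing with $e^{(t-s)\Delta}\phi$ gives the Duhamel formula.

\subsection{Outline for the proof of Theorem \ref{thm:main}}
Existence follows from compactness. Uniqueness rests on four propositions which hold for \emph{every} weak solution $u$.

\begin{proposition}[Regularity below $8\pi$]\label{prop:reg}
Let $\beta<8\pi$, and suppose that $u_t(B_r(x_0))\le\beta$ for $t_0-r^2\le t\le t_0$. Then $u$ is classical in $[t_0-r^2/16,t_0]\times B_{r/4}(x_0)$, and there
\[
r^{2+j}|\nabla^ju|+r^{1+j}|\nabla^jv|\le C(j,\beta,M),\qquad j\ge0 .
\]
\end{proposition}

\begin{corollary}\label{cor:reg}
Let $t_0\ge0$, and let $U$ be an open set containing the heavy atoms of $u_{t_0}$. For $t>0$ close to $t_0$, the solution is classical outside $U$ and satisfies $|\nabla^ju|\le C_jt^{-1-j/2}$ there. In particular, \eqref{decomp} holds for each $t>0$.
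\end{corollary}

For a measure $\rho=f\,dx+\sum_am_a\delta_a$ with finitely many atoms, define
\[
\A(\rho,\phi)=\int f\Delta\phi\,dx+\frac1{4\pi}\iint_{x\ne y}k_\phi\,d\rho\,d\rho .
\]
In this expression the atoms neither diffuse nor interact with themselves.

\begin{proposition}[Identification of the defect]\label{prop:defect}
For almost every $t$, we have $\ell_t(\phi)=\A(u_t,\phi)$ for all $\phi\in C_0^2$.
\end{proposition}

For $\eps\in(0,1)$, we say that $u$ has an \emph{$\eps$-isolated atom} on $[0,T]\times B_{3R}(z)$ if $T\le\eps^2R^2$ and, for each $t\in[0,T]$, there is a point $X(t)\in\overline B_R(z)$ with
\[
m(t):=u_t(\{X(t)\})\ge8\pi,\qquad u_t\big(B_{3R}(z)\setminus\{X(t)\}\big)\le\eps .
\]
The point $X(t)$ is unique. It is continuous in $t$, because $u$ is narrowly continuous.

\begin{proposition}[Persistence of heavy atoms]\label{prop:persist}
Let $m_0=u_0(\{z\})\ge8\pi$ and $\eps\in(0,1)$. For all small $R$ there is $T>0$ such that $u$ has an $\eps$-isolated atom on $[0,T]\times B_{3R}(z)$, with $m_0\le m(t)\le m_0+\eps$.
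\end{proposition}

\begin{proposition}[Estimates near an isolated atom]\label{prop:atom}
For each $\eta>0$ there is $\eps=\eps(\eta,M)$ with the following property. Suppose that $u$ has an $\eps$-isolated atom on $[0,T]\times B_{3R}(z)$. Put $b=K*(u-m\delta_X)$ and $d=\min(\sqrt t,|x-X(t)|)$. Then $|X(t)-X(s)|\le\eta|t-s|^{1/2}$ on $[0,T]$, and
\begin{equation}\label{atomest}
tf+t\,d\,|\nabla f|+\sqrt t\,|b|\le\eta\qquad\text{in }(0,T]\times B_{2R}(z).
\end{equation}
Moreover, $f$ is continuous in this cylinder, $X$ and $m$ are $C^1$ on $(0,T]$, and $\dot X=b(t,X)$, $\dot m=mf(t,X)$.
\end{proposition}

With this structure in hand we compare two solutions.

\begin{proposition}[Local uniqueness]\label{prop:unique}
Two weak solutions with the same initial data coincide on $[0,T]$ for some $T>0$.
\end{proposition}

\subsection{Requisite Linear Estimates}
The three lemmas of this subsection are proved in Appendix \ref{app}. The first is standard.

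\begin{lemma}\label{lem:interior}
Let $w$ be a family of signed measures, bounded in total variation, which solves $\partial_tw-\Delta w+\nabla\cdot(wv+J)=0$ in a cylinder, with $v$ and $J$ bounded. Then $w$ is a H\"older continuous function on each smaller cylinder with the same top. Its norm there depends only on the cylinders and on these bounds.
\end{lemma}

The second controls solutions near a heavy atom, where no boundary condition is imposed.

\begin{lemma}[Barriers]\label{lem:barrier}
There is $\eta_0=\eta_0(M)>0$ with the following property. Let $|X(t)-X(s)|\le\eta_0|t-s|^{1/2}$ on $[0,T]$. Put $y=x-X(t)$, $D=\{0<t\le T,\ 0<|y|\le\sqrt t\}$, and
\[
\Pp=\partial_t-\Delta-a(t)\frac y{|y|^2}\cdot\nabla+\tilde b\cdot\nabla-c,\qquad4\le a\le\frac M{2\pi},\qquad|y||\tilde b|+|y|^2|c|\le\eta_0 .
\]
Let $h$ be $C^1$ in $t$ and $C^2$ in $x$ on $D$, with $|y|^2h$ bounded and $|h|\le\Lambda/t$ on $\{|y|=\sqrt t\}$.
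\begin{itemize}
\item[(i)] If $|\Pp h|\le\Lambda t^{-3/4}|y|^{-5/2}$ in $D$, then $|h|\lesssim\Lambda t^{-3/4}|y|^{-1/2}$ in $D$.
\item[(ii)] If $X\equiv0$, $\Pp h=0$ and $\sqrt t\,(|\tilde b|+|y||c|)\le\eta_0$, then $|h|\le2\Lambda/t$ in $D$.
\end{itemize}
\end{lemma}

We next quote the facts on self-similar solutions that we need. They are contained in Theorem 2 and Propositions 1, 4 and 5 of \cite{BM}, in the numbering of the arXiv version. Part (ii) rests on a version of the spectral gap of Campos and Dolbeault \cite{CD}. Let $L^2(3)$ be the space with norm $\norm{(1+|\xi|^2)^{3/2}h}_2$.

\begin{proposition}[\cite{BM}]\label{prop:BM}
Let $0\le\alpha<8\pi$.
\begin{itemize}
\item[(i)] There is a smooth radial function $G_\alpha\ge0$ of mass $\alpha$, with $G_\alpha$ and $\nabla G_\alpha$ decaying faster than any power, such that $F_\alpha(t,x)=t^{-1}G_\alpha(x/\sqrt t)$ is the only mild solution with data $\alpha\delta_0$.
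\item[(ii)] The operator $h\mapsto\Delta h+\frac12\nabla\cdot(\xi h)-\nabla\cdot(h\,K*G_\alpha+G_\alpha\,K*h)$ generates a strongly continuous semigroup $\mathcal T_\alpha$ on $L^2(3)$. There are $C,\gamma>0$ such that $\norm{\mathcal T_\alpha(\tau)h}_{L^2(3)}\le Ce^{-\gamma\tau}\norm h_{L^2(3)}$ whenever $\int h=0$.
\end{itemize}
\end{proposition}

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $\alpha\ge0$. Put $O=\R^2$ if $\alpha<8\pi$, and $O=\R^2\setminus\{0\}$ otherwise. Let $W$ be continuous on $(0,1]\times O$, with $\sup_s\norm{W(s)}_1<\infty$ and
\begin{equation}\label{zerodata}
|\pair{W(s),\phi}|\le C\sum_{j=1}^3s^{j/2}\norm{\nabla^j\phi}_\infty,\qquad\phi\in C_c^\infty(O).
\end{equation}
Suppose that one of the following holds in $(0,1)\times O$, in the sense of distributions:
\begin{itemize}
\item[(a)] $\alpha\ge8\pi$ and $\partial_sW-\Delta W+\nabla\cdot(\alpha KW)=0$;
\item[(b)] $\alpha<8\pi$, $|W|\le C/s$ and $\partial_sW-\Delta W+\nabla\cdot(W\,K*F_\alpha+F_\alpha\,K*W)=0$.
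\end{itemize}
Then $W\equiv0$.
\end{lemma}

\section{Existence and Uniqueness: Proof of Theorem \ref{thm:main}}
We begin with compactness, then prove Propositions \ref{prop:reg}--\ref{prop:unique} in order, and conclude in \S\ref{sec:final}.

\subsection{Compactness}
Fix a countable set $\mathcal D=-\mathcal D\subset C_c^\infty$ which is dense in $C_0^2$.

\begin{lemma}\label{lem:compact}
Let $\theta_n$ be as in Theorem \ref{thm:stab}, or $\theta_n\equiv1$. Let $u^n\in C([0,T];\Mp)$ have constant masses, bounded by $M$. Suppose that, for each $\phi\in\mathcal D$, $u^n$ satisfies \eqref{weak} with $\theta_n(|x-y|)k_\phi$ in place of $k_\phi$, up to an error which tends to zero uniformly in $s,t$. Then a subsequence converges vaguely, uniformly in $t$, to a weak solution. If $u_0^n$ converges narrowly, the convergence holds in $C([0,T];\Mp)$.
\end{lemma}

\begin{proof}
The bound \eqref{Lip} holds for $u^n$ and $\phi\in\mathcal D$, up to a vanishing error. By the Arzel\`a-Ascoli argument, a subsequence converges vaguely, uniformly in $t$, to a vaguely continuous curve $u$.

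For $r>0$, let $k^r=\max(k_\phi,0)$ on $\{|x-y|\le r\}$ and $k^r=k_\phi$ elsewhere. This function is upper semicontinuous and tends to zero at infinity, and $\theta_nk_\phi\le k^r+o(1)$ uniformly as $n\to\infty$. Hence
\[
\limsup_n\iint\theta_nk_\phi\,du_t^ndu_t^n\le\iint k^r\,du_tdu_t .
\]
As $r\to0$, $k^r$ decreases to $k_\phi$. Fatou's lemma gives \eqref{weak} for $\phi\in\mathcal D$, and then for all $\phi$ by density. So $u$ conserves mass and is narrowly continuous. If $u^n_0$ converges narrowly, the masses converge, and vague convergence improves to narrow convergence.
\end{proof}

\subsection{Proof of Proposition \ref{prop:reg} and Corollary \ref{cor:reg}}
Scale so that $r=1$, $t_0=0$ and $x_0=0$. Fix $|x_1|\le1/2$, $t_1\in[-1/2,0]$ and $\varrho\in(0,1)$. For $t\le t_1$ put
\[
s=t_1+\varrho^2-t,\qquad\phi(t,x)=e^{-|x-x_1|^2/4s},\qquad E(t)=\pair{u_t,\phi}.
\]
Then $\partial_t\phi+\Delta\phi=-\phi/s$. By \eqref{radial} off the diagonal, and by $-\nabla^2\phi\le(\phi/2s)\,\mathrm{Id}$ on it,
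\begin{equation}\label{gauss}
k_\phi(x,y)\le\frac{\phi(x)+\phi(y)}{4s}.
\end{equation}
Suppose that $u_t(B_l(x_1))\le\beta$, and let $0<\kappa\le1/2$. We use \eqref{gauss} when both points lie in $B_l(x_1)$. Now let $|y-x_1|\ge l$. If $|x-x_1|\le\kappa l$, then
\[
k_\phi(x,y)\le\frac2l\big(|\nabla\phi(x)|+|\nabla\phi(y)|\big)\le\frac\kappa s\phi(x)+C(l).
\]
If $|x-x_1|>\kappa l$, then \eqref{gauss} gives $k_\phi\le C(\kappa,l)$. Altogether,
\[
E'\le-\frac\gamma sE+C(\kappa,l,M),\qquad\gamma=1-\frac\beta{8\pi}-\frac{M\kappa}{2\pi}<1 .
\]
Thus $(s^{-\gamma}E)'\le Cs^{-\gamma}$, and the right-hand side is integrable at $s=0$.

First take $l=1/2$ and $\kappa$ so small that $\gamma>0$. Integrating from $t=-1$ gives $u_{t_1}(B_\varrho(x_1))\le C\varrho^{2\gamma}$. Hence we can choose a new $l$ such that $u_t(B_l(x_1))\le\pi$ for $t\in[-1/2,0]$. We repeat the argument from $t=-1/2$, with $\beta=\pi$ and with $\kappa$ so small that $\gamma\ge3/4$. This gives
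\[
u_t(B_\varrho(x_1))\le C\varrho^{3/2},\qquad|x_1|\le\tfrac12,\quad-\tfrac14\le t\le0 .
\]
So in this cylinder $u$ has no atoms and $\int|x-y|^{-1}du_t(y)$ is bounded. For test functions supported there, \eqref{weak} applied to $\pm\phi$ is an equality and can be desymmetrized. Therefore $u$ solves \eqref{PKS} with a bounded drift $v$, and it is H\"older continuous by Lemma \ref{lem:interior}. Locally $v$ is one space derivative smoother than $u$, so interior parabolic estimates give all the higher bounds. This proves the proposition.

For the corollary, note that there are $r>0$ and $\beta<8\pi$ with $u_{t_0}(B_{2r}(x))\le\beta$ for all $x\notin U$. Otherwise compactness and tightness would produce a heavy atom outside $U$. By \eqref{Lip}, we have $u_t(B_r(x))\le(\beta+8\pi)/2$ for these $x$ and for $t$ near $t_0$. Now apply the proposition with radius a small multiple of $\sqrt t$. Taking $t=t_0>0$ and shrinking $U$ gives \eqref{decomp}.\qed

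\subsection{Proof of Proposition \ref{prop:defect}}
For almost every $t$, the inequality \eqref{weak} for $\pm\phi$ gives $|\ell_t(\phi)-\A(u_t,\phi)|\lesssim\sum_a|\nabla^2\phi(a)|$, where $a$ runs over the finitely many atoms of $u_t$. The left-hand side is the absolute value of a linear functional. Hence there are symmetric matrices $S_t(a)$ with
\[
\ell_t(\phi)=\A(u_t,\phi)+\sum_aS_t(a):\nabla^2\phi(a).
\]
Let $\zeta,q\in C_c^\infty$, with $q$ even. For $0<r<1$ put
\[
\phi_{r,t}(x)=r^2\zeta(x)\int q\Big(\frac{x-y}r\Big)\zeta(y)\,du_t(y),\qquad J_r(t)=\pair{u_t,\phi_{r,t}}.
\]
By symmetry, $J_r(t')-J_r(t)=\pair{u_{t'}-u_t,\phi_{r,t}+\phi_{r,t'}}$. The Hessians of $\phi_{r,t}$ are uniformly bounded, and $t\mapsto\phi_{r,t}$ is continuous into $C_0^2$. So the $J_r$ are uniformly Lipschitz, and $J_r'(t)=2\ell_t(\phi_{r,t})$ almost everywhere.

As $r\to0$, we have $\nabla\phi_{r,t}\to0$ uniformly and $\nabla^2\phi_{r,t}(x)\to\zeta(x)^2u_t(\{x\})\nabla^2q(0)$ pointwise. By dominated convergence, $\A(u_t,\phi_{r,t})\to0$. Therefore
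\[
J_r'(t)\longrightarrow2\sum_a\zeta(a)^2\,u_t(\{a\})\,S_t(a):\nabla^2q(0)
\]
boundedly, for almost every $t$. Since $J_r=O(r^2)$, the limit vanishes almost everywhere. Now let $\zeta$ run over a countable family of cut-offs which can isolate each point of any finite set, and let $\nabla^2q(0)$ run over a basis of the symmetric matrices. This shows that $S_t=0$ for almost every $t$.\qed

\subsection{Proof of Proposition \ref{prop:persist}}
Put $\psi(x)=(1-|x|^2)_+^2$ and $\omega(x)=\min(|x|^2,|x|^{-2})$. Note that $\omega\le1-\psi$. The following inequality is the key to the critical mass.

\begin{lemma}[Monotonicity]\label{lem:mono}
There is $\eps_1=\eps_1(M)\in(0,1)$ with the following property. Let $\rho=f\,dx+\sum_am_a\delta_a\in\Mp$ have mass at most $M$, with all $m_a\ge8\pi$. Suppose that $\int\nabla\psi\,d\rho=0$ and $\int\omega\,d\rho\le\eps_1$. Then
\[
\A(\rho,\psi)\ge I-8\big(8\pi-\pair{\rho,\psi}\big)_+,\qquad\text{where } I=\int_{B_1}|x|^2d\rho .
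\]
\end{lemma}

\begin{proof}
Write $B=B_1$, and note that $I\le\eps_1$. In $B$ we have $\nabla\psi=-4(1-|x|^2)x$ and $\Delta\psi=16|x|^2-8$. The centering hypothesis reads
\begin{equation}\label{center}
\int_B(1-|x|^2)\,x\,d\rho=0 .
\end{equation}
For distinct $x,y\in B$, formula \eqref{radial} and the bound $\big||x|^2-|y|^2\big|\le|x-y||x+y|$ give
\[
k_\psi(x,y)\ge4\big(1-|x|^2-|y|^2-x\cdot y\big).
\]
For $x\in B$ and $y\notin B$ we use complex notation:
\[
k_\psi(x,y)=4(1-|x|^2)\operatorname{Re}\Big(-\frac xy+\frac{x^2}{y(x-y)}\Big)\ge-4(1-|x|^2)\frac{x\cdot y}{|y|^2}-\frac{8|x|^2}{|y|^2}.
\]
Here we used $|x-y|\ge|y|(1-|x|)$. The first term on the right integrates to zero by \eqref{center}. Pairs with both points outside $B$ contribute nothing. Hence $\A(\rho,\psi)\ge\Pi-\frac4\pi\eps_1I$, where
\[
\Pi=\int_B(16|x|^2-8)f\,dx+\frac1\pi\iint_{B\times B,\ x\neq y}\big(1-|x|^2-|y|^2-x\cdot y\big)\,d\rho\,d\rho .
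\]

\emph{Case 1: there is no atom in $B$.} Let $p=\int_B(1-|x|^2)d\rho$, so that $p\ge\pair{\rho,\psi}$. By \eqref{center}, $|\int_Bx\,d\rho|=|\int_B|x|^2x\,d\rho|\le I$. Therefore
\[
\Pi=8I-8p+\frac1\pi\Big(p^2-I^2-\Big|\int_Bx\,d\rho\Big|^2\Big)\ge\Big(8-\frac{2\eps_1}\pi\Big)I+\frac p\pi(p-8\pi).
\]
The last term is at least $-8(8\pi-\pair{\rho,\psi})_+$, and the claim follows.

\emph{Case 2: there are atoms in $B$.} Each of them satisfies $|a|\le\sqrt{\eps_1}$. Let $\bar m=\int_Bf$. The diffusion term and the pairs consisting of an atom and a point of $f$ contribute at least
\[
\int_B\Big(16|x|^2-8+16(1-|x|^2)-\frac{4M}\pi\sqrt{\eps_1}\Big)f\,dx=\Big(8-\frac{4M}\pi\sqrt{\eps_1}\Big)\bar m .
\]
Pairs of points of $f$ contribute at least $-\frac3\pi\eps_1\bar m$. Pairs of distinct atoms contribute at least $\frac1\pi(1-3\eps_1)\sum_{a\ne a'}m_am_{a'}$. So for small $\eps_1$,
\[
\Pi\ge4\bar m+\frac1{2\pi}\sum_{a\ne a'\in B}m_am_{a'}.
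\]
If $B$ contains two or more atoms, then $\Pi\ge2\ge2I$. If it contains only one, then \eqref{center} gives $m_a(1-|a|^2)|a|\le\bar m$, so $I\le2\bar m$ and again $\Pi\ge2I$. In both cases $\A(\rho,\psi)\ge I$.
\end{proof}

Although $\psi$ is only $C^{1,1}$, Proposition \ref{prop:defect} applies to $\psi_{x,r}=\psi((\cdot-x)/r)$ whenever $u_t$ has no atom on $\partial B_r(x)$. Indeed, $\psi_{x,r}$ is the sum of a function in $C_c^\infty$ and a $C^{1,1}$ function supported in a thin annulus, on which $u$ is classical near time $t$.

We now prove the proposition. We may assume that $z=0$ and $3\eps\le\eps_1$. Take $R$ so small that $u_0(\overline B_{3R})<m_0+\eps$. Then take $T\le\eps^2R^2$ such that, for $t\le T$,
\[
u_t(B_{3R})\le m_0+\eps,\qquad u_t(B_{R/2})\ge m_0-\eps .
\]
Let $r<R/2$ satisfy $Mr^2\le\eps R^2$, and put
\[
\lambda(t)=\max_{|x|\le R}\pair{u_t,\psi_{x,r}}.
\]
This function is Lipschitz by \eqref{Lip}, and $\lambda(0)\ge m_0$.

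Consider a time $t>0$ with $\lambda(t)>m_0-\eps$, and a maximizer $x$. The ball $B_r(x)$ has mass greater than $2\eps$, so it meets $B_{R/2}$. Hence $|x|<R$. Let $\rho$ be the image of $u_t$ under $y\mapsto(y-x)/r$. Since the maximum is interior, $\int\nabla\psi\,d\rho=0$. Also
\[
\int\omega\,d\rho\le u_t(B_{3R})-\lambda(t)+\frac{Mr^2}{R^2}\le3\eps .
\]
In particular, there is no atom on $\partial B_r(x)$. The function $t'\mapsto\pair{u_{t'},\psi_{x,r}}$ touches $\lambda$ from below at $t$. So for almost every such $t$, Lemma \ref{lem:mono} gives
\[
\lambda'(t)=r^{-2}\A(\rho,\psi)\ge-8r^{-2}(m_0-\lambda(t))_+ .
\]
Gr\"onwall's inequality and continuity now show that $\lambda\ge m_0$ on $[0,T]$. The time $T$ does not depend on $r$. Letting $r\to0$ at fixed $t$, we find an atom of mass at least $m_0$ in $\overline B_R$. The remaining mass in $B_{3R}$ is at most $\eps$.\qed

\subsection{Proof of Proposition \ref{prop:atom}}
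We may take $z=0$ and $\eps\le\eta$ with $\eta$ small, and it suffices to prove the bounds with $C\eta$ in place of $\eta$. Put $y=x-X(t)$ and $a=m/2\pi\ge4$. Away from the atom $u$ is classical for $t>0$, and
\begin{equation}\label{feq}
\partial_tf-\Delta f-a\frac y{|y|^2}\cdot\nabla f+b\cdot\nabla f=f^2 .
\end{equation}

\emph{Step 1: the curve is H\"older continuous.} For $s<t$, put $r=\sqrt{t-s}\le\eps R$ and use the vector-valued test function
\begin{equation}\label{lintest}
\phi(x)=(x-X(s))\,\chi\big((x-X(s))/r\big).
\end{equation}
The off-diagonal part of $B_{3R}\times B_{3R}$ has $u\otimes u$-measure at most $2M\eps$. For all other pairs, $|k_\phi|\lesssim1/R$. Hence $|\A(u_\tau,\phi)|\lesssim\eps/r$. As long as $|X(\tau)-X(s)|\le r/2$, we also have
\[
\pair{u_\tau-u_s,\phi}=m(\tau)(X(\tau)-X(s))+O(\eps r).
\]
By Proposition \ref{prop:defect} and continuity, $|X(\tau)-X(s)|\lesssim\eps r$ for all $\tau\in[s,t]$.

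\emph{Step 2: scale-invariant bounds.} Let $x\in B_{2R}$ with $d=d(t,x)>0$. By Step 1, the cylinder $[t-d^2/4,t]\times B_{d/2}(x)$ does not meet the atom, so its time slices have mass at most $\eps$. Proposition \ref{prop:reg} gives $|\nabla^jf|\le C_jd^{-2-j}$ in $B_{d/8}(x)$. Interpolating with the mass bound, we get $d^2f+d^3|\nabla f|\le\eta$ in $B_{d/16}(x)$ when $\eps$ is small. Splitting the integral which defines $b$ into this ball, the rest of $B_{3R}$, and the exterior, we get $|b|\lesssim\eta/d$. This proves \eqref{atomest} where $|y|\ge\sqrt t$.

\emph{Step 3: the velocity of the atom.} Apply Lemma \ref{lem:barrier}(i) to \eqref{feq}, with $c=f$. It gives
\begin{equation}\label{half}
f\lesssim\eta\,t^{-3/4}|y|^{-1/2},\qquad|y|\le\sqrt t .
\end{equation}
Consequently $|b|\lesssim\eta/\sqrt t$ throughout $B_{2R}$, and $b$ and $m$ are continuous for $t>0$. For $\phi$ supported in $B_{2R}$ we can now desymmetrize:
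\begin{equation}\label{desym}
\A(u,\phi)=\int f(\Delta\phi+v\cdot\nabla\phi)\,dx+m\,b(t,X)\cdot\nabla\phi(X).
\end{equation}
Fix $s>0$, and use \eqref{lintest} with $t\downarrow s$. By \eqref{half}, the integrals of $f$ and $f|v|$ over $B_r(X(s))$ are $O(r^{3/2})$ and $O(r^{1/2})$, with constants depending on $s$. So
\[
m(t)(X(t)-X(s))=\int_s^tm\,b(\tau,X(\tau))\,d\tau+O(r^{5/2}).
\]
Dividing by $r^2=t-s$ shows that $X$ has the continuous right derivative $b(t,X)$. Hence $X$ is $C^1$, and $|\dot X|\lesssim\eta/\sqrt t$.

\emph{Step 4: boundedness.} The function $g(t,y)=f(t,X(t)+y)$ solves
\begin{equation}\label{geq}
\Pp_0g:=\partial_tg-\Delta g-a\frac y{|y|^2}\cdot\nabla g+\tilde b\cdot\nabla g=g^2,\qquad\tilde b=b(t,X+y)-\dot X .
\end{equation}
By \eqref{half}, Lemma \ref{lem:barrier}(ii) applies with $c=g$, and gives $g\lesssim\eta/t$. The interior gradient estimate for this linear equation, on cylinders of radius $|y|/2$, gives $|\nabla g|\lesssim\eta/(t|y|)$. This completes the proof of \eqref{atomest}.

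\emph{Step 5: continuity, and the equation for $m$.} Fix $t_0>0$. For small $r$, let $o_r$ be the oscillation of $g$ on $Q_r=(t_0-r^2,t_0]\times\{0<|y|<r\}$, and let $\Gamma$ bound $g^2$ near time $t_0$. The two functions
\[
g-\inf_{Q_r}g+\Gamma(t-t_0+r^2),\qquad\sup_{Q_r}g-g+\Gamma(t-t_0+r^2)
\]
are non-negative supersolutions of $\Pp_0$ in $Q_r$, and their sum is at least $o_r$. Put $t_1=t_0-r^2/4$. By the weak Harnack inequality \cite{LiebermanBook} in the annulus $r/4<|y|<r$, one of them is at least $c_0o_r$ on $[t_1,t_0]\times\{|y|=r/2\}$, with $c_0=c_0(M)\in(0,1)$. On $[t_1,t_0]\times\{0<|y|<r/2\}$ we compare it with the subsolutions
\[
\frac{4c_0o_r}{r^2}\Big(t-t_1+\frac{|y|^2}4-\frac{r^2}{16}\Big)-\kappa|y|^{-3},\qquad\kappa\downarrow0 .
\]
It follows that it is at least $c_0o_r/2$ on $Q_{r/4}$. Thus $o_{r/4}\le(1-c_0/2)o_r+\Gamma r^2$, locally uniformly in $t_0$. So $g$ extends continuously to $y=0$.

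Finally, test with $\chi_r(x-X(t))$, where $\chi_r=\chi(\cdot/r)$. By \eqref{desym},
\[
\frac d{dt}\Big(m+\int g\chi_r\Big)=\int g\Big(\Delta\chi_r-a\frac y{|y|^2}\cdot\nabla\chi_r+\tilde b\cdot\nabla\chi_r\Big)dy .
\]
As $r\to0$, the right-hand side tends to $2\pi a\,g(t,0)$, locally uniformly in $t$. Hence $\dot m=mf(t,X)$.\qed

\subsection{Proof of Proposition \ref{prop:unique}}
Let $u^1,u^2$ be weak solutions with data $\mu$, and let $z_i$ be the heavy atoms of $\mu$, if there are any. We work on $0<t\le T$ with $T$ small. In this subsection constants may depend on $u^1,u^2$ but not on $T$, and $o(1)$ denotes a quantity which tends to zero as $T\to0$, uniformly in $t\le T$.

By Corollary \ref{cor:reg} and Propositions \ref{prop:persist} and \ref{prop:atom}, we have $u^l=f^l+\sum_im_i^l\delta_{X_i^l}$ for $l=1,2$, with $m_i^l=\mu(\{z_i\})+o(1)$. Let $v^l=K*u^l$, $b_i^l=K*(u^l-m_i^l\delta_{X_i^l})$ and $d^l=\min(\sqrt t,\min_i|x-X_i^l|)$. The same results give $tf^l+td^l|\nabla f^l|\lesssim1$ on $\R^2$. Since $\eps$ in Proposition \ref{prop:persist} is arbitrary, we also have, for each fixed $L$,
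\begin{gather}
tf^l+td^l|\nabla f^l|+\sqrt t\,|b_i^l|=o(1)\quad\text{in }B_{L\sqrt t}(z_i),\label{small1}\\
\frac{|X_i^l-z_i|}{\sqrt t}+\sqrt t\,|\dot X_i^l|+\int\frac{\sqrt t\,f^l}{\sqrt t+|x-z_i|}\,dx=o(1).\label{small2}
\end{gather}

\emph{Step 1: the norm.} Let $\tilde\chi(t,y)=\chi(y/\sqrt t)$. We separate the mass near each heavy atom from the rest:
\[
g_i^l(t,y)=f^l(t,X_i^l+y),\qquad\rho_i^l=m_i^l\delta_{X_i^l}+(\tilde\chi g_i^l)(\cdot-X_i^l),\qquad\bar f^l=u^l-\sum_i\rho_i^l .
\]
With $\Omega_t^\theta=\{x:|x-z_i|\ge\theta\sqrt t\text{ for all }i\}$, the function $\bar f^l$ is supported in $\Omega_t^{1/2}$. The differences are
\[
w=f^1-f^2,\quad\bar w=\bar f^1-\bar f^2,\quad h_i=g_i^1-g_i^2,\quad\xi_i=X_i^1-X_i^2,\quad\sigma_i=m_i^1-m_i^2 .
\]
Taking suprema over $0<t\le T$ and over $i$, define
\begin{gather*}
N_\infty=\sup t\norm{\bar w}_\infty,\qquad N_1=\sup\norm{\bar w}_1,\\
H=\sup\sup_{|y|\le\sqrt t}t^{3/4}|y|^{1/2}|h_i|,\qquad P=\sup\Big(\frac{|\xi_i|}{\sqrt t}+|\sigma_i|\Big).
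\end{gather*}
The sum $N=N_\infty+N_1+H+P$ is finite, and we must show that it vanishes for some $T$. We write $E$ for any quantity of the form
\[
E=N_\infty^{1/4}N^{3/4}+o(1)N .
\]
Steps 2--5 prove that $N\lesssim E$. Step 6 proves that $N_\infty=o(1)N$.

\emph{Step 2: the velocities.} We have
\begin{equation}\label{rhodiff}
\rho_i^1-\rho_i^2=\sigma_i\delta_{X_i^1}+m_i^2(\delta_{X_i^1}-\delta_{X_i^2})+(\tilde\chi h_i)(\cdot-X_i^1)+r_i ,
\end{equation}
where $r_i$ is the difference of the translates of $\tilde\chi g_i^2$ by $X_i^1$ and by $X_i^2$. The gradient of $\tilde\chi g_i^2$ is supported in $|y|\le\sqrt t$ and is bounded by $o(1)/(t|y|)$. So the mean value theorem gives $\norm{r_i}_1=o(1)N$. Since $w$ is $\bar w$ plus the last two terms of \eqref{rhodiff}, summed over $i$, we get $\norm w_1\lesssim N$. Estimating the four terms in the same way, we obtain for each fixed $\theta>0$ and small $T$
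\begin{equation}\label{outer}
|w|\lesssim_\theta\frac Nt,\qquad|K*(\rho_i^1-\rho_i^2)|\lesssim_\theta\frac N{\sqrt t+|x-z_i|}\qquad\text{in }\Omega_t^\theta .
\end{equation}
By \eqref{vel},
\begin{equation}\label{Kwbar}
\norm{K*\bar w}_\infty\lesssim(N_1N_\infty/t)^{1/2}\lesssim E/\sqrt t .
\end{equation}
Next, for $x\in B_{2\sqrt t}(z_i)$, the bounds \eqref{small1} and \eqref{small2} give
\[
|\nabla K*\bar f^2(x)|\lesssim\sup_{B_{4\sqrt t}(z_i)}\big(\bar f^2+\sqrt t\,|\nabla\bar f^2|\big)+\int_{|x'-z_i|>3\sqrt t}\frac{\bar f^2(x')}{|x'-z_i|^2}dx'=\frac{o(1)}t .
\]
Now write $b_i^l=K*\bar f^l+(K*(\tilde\chi g_i^l))(\cdot-X_i^l)+\sum_{j\ne i}K*\rho_j^l$. We have $|K*(\tilde\chi h_i)|\lesssim H/\sqrt t$. The terms with $j\neq i$ are generated at a fixed distance from $z_i$, and their differences are $O(N)$. Therefore
\begin{equation}\label{bdiff}
|b_i^1(t,X_i^1+y)-b_i^2(t,X_i^2+y)|\lesssim(H+E)/\sqrt t,\qquad|y|\le\sqrt t .
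\end{equation}

\emph{Step 3: the bounds on $H$ and $\xi_i$.} We drop the index $i$. Subtracting the two copies of \eqref{geq} gives
\[
\Pp_0^1h-(g^1+g^2)h=\Big(\frac\sigma{2\pi}\frac y{|y|^2}-(\tilde b^1-\tilde b^2)\Big)\cdot\nabla g^2 ,
\]
where superscripts refer to the two solutions. By \eqref{small1} and \eqref{bdiff}, for $|y|\le\sqrt t$ the right-hand side is at most $o(1)Nt^{-1}|y|^{-2}\le o(1)Nt^{-3/4}|y|^{-5/2}$. On $|y|=\sqrt t$ we have $h=\bar f^1(X^1+y)-\bar f^2(X^2+y)$, so there $t|h|\le N_\infty+o(1)N$. Lemma \ref{lem:barrier}(i) gives $H\lesssim E$. Since $\xi(0)=0$, taking $y=0$ in \eqref{bdiff} then gives
\begin{equation}\label{xi}
H+\sqrt t\,|\dot\xi_i|+|\xi_i|/\sqrt t\lesssim E .
\end{equation}

\emph{Step 4: the flux.} Let $U_t=\bigcup_iB_{2\sqrt t}(z_i)$. We claim that, for smooth $\phi\in C_0^2$,
\begin{equation}\label{flux}
\big|\A(u^1_t,\phi)-\A(u^2_t,\phi)-\pair{\bar w,\Delta\phi}\big|\lesssim E\Big(\frac{\norm{\nabla\phi}_\infty}{\sqrt t}+\sup_{U_t}|\nabla^2\phi|+\sqrt t\,\sup_{U_t}|\nabla^3\phi|\Big).
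\end{equation}
As in \eqref{desym}, $\A(u^l,\phi)$ is the sum of $\pair{\bar f^l,\Delta\phi+v^l\cdot\nabla\phi}$ and of the terms
\begin{equation}\label{inner}
m_i^l\dot X_i^l\cdot\nabla\phi(X_i^l)+\int\tilde\chi g_i^l\Big[\Delta\phi+\Big(b_i^l-\frac{m_i^l}{2\pi}\frac y{|y|^2}\Big)\cdot\nabla\phi\Big](X_i^l+y)\,dy .
\end{equation}
For the first part, \eqref{vel} gives $\norm{v^1}_{L^4(\Omega_t^{1/2})}\lesssim t^{-1/4}$, and interpolation gives
\begin{equation}\label{43}
\norm{\bar w}_{4/3}\le N_1^{3/4}N_\infty^{1/4}t^{-1/4}\le Et^{-1/4}.
\end{equation}
By \eqref{outer}, \eqref{Kwbar} and \eqref{small2}, $\norm{\bar f^2(v^1-v^2)}_1\lesssim E/\sqrt t$. Hence $\norm{\bar f^1v^1-\bar f^2v^2}_1\lesssim E/\sqrt t$.

In \eqref{inner} we change one factor at a time. Changing $g_i^l$, $b_i^l$ or $\dot X_i^l$ costs at most the right-hand side of \eqref{flux}, by \eqref{bdiff} and \eqref{xi}. So does moving the point at which the derivatives of $\phi$ are evaluated, by \eqref{xi}. Changing $m_i^l$ costs at most
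\[
|\sigma_i|\Big(|\dot X_i^l|+\int\frac{\tilde\chi g_i^l}{|y|}dy\Big)\norm{\nabla\phi}_\infty\le o(1)N\frac{\norm{\nabla\phi}_\infty}{\sqrt t}.
\]
This proves \eqref{flux}.

\emph{Step 5: the bounds on $\sigma_i$ and $N_1$.} Fix $t$ and take $\phi=\chi((x-z_i)/4\sqrt t)$, which is locally constant on $U_s$ for $s\le t$. By Proposition \ref{prop:defect}, \eqref{flux} and \eqref{43},
\[
|\pair{u_t^1-u_t^2,\phi}|\lesssim E\int_0^t\big(s^{-1/4}t^{-3/4}+s^{-1/2}t^{-1/2}\big)ds\lesssim E .
\]
On the other hand, $\pair{u_t^1-u_t^2,\phi}=\sigma_i+O(H+N_\infty)$. So $P\lesssim E$.

Next let $\phi_0\in C_c^\infty$ be supported in $\Omega_t^3$, with $|\phi_0|\le1$, and put $\phi(s)=e^{(t-s)\Delta}\phi_0$. Then $\norm{\nabla\phi(s)}_\infty\lesssim(t-s)^{-1/2}$, and $|\nabla^j\phi(s)|\lesssim t^{-j/2}$ on $U_t$. We have
\[
\frac d{ds}\pair{u_s^1-u_s^2,\phi}=\big[\A(u_s^1,\phi)-\A(u_s^2,\phi)-\pair{\bar w,\Delta\phi}\big]-\sum_i\pair{\rho_i^1-\rho_i^2,\Delta\phi}.
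\]
By \eqref{flux}, \eqref{rhodiff} and the bounds on $H$ and $P$, this is $O\big(E(s^{-1/2}(t-s)^{-1/2}+t^{-1})\big)$. Integrating over $(0,t)$ gives $\norm{\bar w(t)}_{L^1(\Omega_t^3)}\lesssim E$. The complement of $\Omega_t^3$ has area $O(t)$ and contributes $O(N_\infty)$. Thus $N_1\lesssim E$. We have proved
\begin{equation}\label{NE}
N\lesssim N_\infty^{1/4}N^{3/4}+o(1)N .
\end{equation}
We also record a direct consequence of \eqref{flux}, which is invariant under scaling:
\begin{equation}\label{weakdiff}
|\pair{u_t^1-u_t^2,\phi}|\lesssim N\sum_{j=1}^3t^{j/2}\norm{\nabla^j\phi}_\infty,\qquad\phi\in C_c^\infty .
\end{equation}

\emph{Step 6: rescaling.} Suppose that $N(T)>0$ for all small $T$. We show that $N_\infty=o(1)N$, which contradicts \eqref{NE}.

If this fails, there are $T_n\to0$, $t_n\le T_n$ and $x_n\in\Omega_{t_n}^{1/2}$ such that $t_n|\bar w(t_n,x_n)|\ge2c_1N(T_n)$, for some $c_1>0$. Since $|\bar w|\le|w|+o(1)N/t$, for large $n$ we have
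\begin{equation}\label{nontrivial}
t_n|w(t_n,x_n)|\ge c_1N(T_n).
\end{equation}
Pass to a subsequence along which $x_n\to x_*\in\R^2\cup\{\infty\}$ and, if $x_*$ is finite, $|x_n-x_*|/\sqrt{t_n}$ converges in $[0,\infty]$. If $x_*$ and this limit are both finite, put $p_n=x_*$ and $\alpha=\mu(\{x_*\})$. Otherwise put $p_n=x_n$ and $\alpha=0$.

Rescale both solutions about $p_n$ by the length $\sqrt{t_n}$. We denote the results by $u^{l,n}$, $f^{l,n}$, $v^{l,n}$, and the new time by $s\in[0,1]$. The rescaled data converge vaguely to $\alpha\delta_0$. All heavy atoms escape to infinity, except the one at $p_n$ when $\alpha\ge8\pi$. Let $O$ be as in Lemma \ref{lem:rigid}. Along a subsequence, the rescaled points $x_n$ converge to some $\zeta\in O$. Put
\[
W_n=\frac{f^{1,n}-f^{2,n}}{N(T_n)},\qquad V_n=\frac{v^{1,n}-v^{2,n}}{N(T_n)}.
\]
Then $\norm{W_n(s)}_1\lesssim1$. On each compact subset of $(0,1]\times O$, for large $n$,
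\[
\partial_sW_n-\Delta W_n+\nabla\cdot(W_nv^{1,n}+f^{2,n}V_n)=0 ,
\]
and $W_n$, $V_n$, $v^{1,n}$, $f^{2,n}$ are uniformly bounded there, by \eqref{outer}, \eqref{Kwbar} and the a priori bounds. By Lemma \ref{lem:interior}, a subsequence of $W_n$ converges locally uniformly in $(0,1]\times O$ to a function $W$. It is bounded in $L^1$ by Fatou's lemma, and satisfies \eqref{zerodata} by \eqref{weakdiff}. By \eqref{nontrivial}, $|W(1,\zeta)|\ge c_1$.

If $\alpha\ge8\pi$, then \eqref{small1} and \eqref{small2} show that $f^{2,n}\to0$ and $v^{1,n}\to\alpha K$ locally uniformly in $(0,1]\times O$. So $W$ satisfies (a) of Lemma \ref{lem:rigid}.

If $\alpha<8\pi$, then by Lemma \ref{lem:compact} a subsequence of $u^{l,n}$ converges to a weak solution with data $\alpha\delta_0$. This solution is bounded by $C/s$, hence it is mild, and so it equals $F_\alpha$ by Proposition \ref{prop:BM}(i). The gradient bounds make the convergence locally uniform. Mass at distance greater than $L$ contributes $O(1/L)$ to the velocity, so $v^{1,n}\to K*F_\alpha$ locally uniformly. In the same way $V_n\to K*W$, since the contributions of the escaping heavy atoms vanish by \eqref{outer}. Finally $|W|\le1/s$. So $W$ satisfies (b) of Lemma \ref{lem:rigid}.

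In both cases the lemma gives $W\equiv0$, a contradiction. Hence $N(T)=0$ for some $T>0$, which means that $u^1=u^2$ on $[0,T]$.\qed

\subsection{Final Step of Theorem \ref{thm:main}}\label{sec:final}
Take $\theta_n(r)=r^2/(r^2+1/n)$. Then $K_n$ is bounded and Lipschitz, so the equation with kernel $K_n$ has a global solution $u^n\in C([0,\infty);\Mp)$ with data $\mu$ \cite{Sznitman}. For any bounded kernel $K_n$ of our form, symmetrization gives
\begin{equation}\label{approx}
\frac d{dt}\pair{u^n_t,\phi}=\pair{u^n_t,\Delta\phi}+\frac1{4\pi}\iint_{x\ne y}\theta_n(|x-y|)\,k_\phi\,du^n_tdu^n_t .
\end{equation}
Mass is conserved as before, and $k_\phi\ge0$ on the diagonal. So Lemma \ref{lem:compact} applies on every bounded interval, and produces a global weak solution with data $\mu$.

Now let $u^1,u^2$ be weak solutions on $[0,T)$ with the same data, and let $t_*$ be the supremum of the times up to which they agree. If $t_*<T$, then $u^1_{t_*}=u^2_{t_*}$ by continuity. Proposition \ref{prop:unique}, applied from time $t_*$, contradicts the definition of $t_*$. This proves uniqueness.

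The decomposition \eqref{decomp} is Corollary \ref{cor:reg}. Proposition \ref{prop:defect} is precisely \eqref{Poupaud} with $\nu_t=4\pi\,\mathrm{Id}\sum_jm_j\delta_{X_j}$. This defect measure is admissible because $8\pi m_j\le m_j^2$.\qed

\section{Continuous Dependence on Initial Data and Kernel}
\subsection{Proof of Theorem \ref{thm:stab}}
In cases (i) and (ii), Lemma \ref{lem:compact} and \eqref{approx} show that every subsequence has a further subsequence which converges in $C([0,T];\Mp)$ to a weak solution with data $\mu$. By Theorem \ref{thm:main} the limit is $u$. So the whole sequence converges.

In case (iii), It\^o's formula gives the integrated form of \eqref{approx}, plus a martingale whose quadratic variation on $[0,T]$ is at most $2M^2T\norm{\nabla\phi}_\infty^2/n$. By Doob's inequality and a diagonal argument, every subsequence has a further subsequence along which, almost surely, $u_0^n\to\mu$ and these martingales tend to zero uniformly on $[0,T]$ for each $\phi\in\mathcal D$. Here we realize all the systems on one probability space. The deterministic argument then applies path by path, and gives $u^n\to u$ almost surely along that subsequence. Hence $u^n\to u$ in probability.\qed

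\section{Dynamics of the Atoms}
\subsection{Proof of Theorem \ref{thm:structure}}
\emph{Part (i).} A mild solution has no atoms at positive times, so by Proposition \ref{prop:persist} its data have no heavy atom. Conversely, suppose that $u_t$ has no heavy atom for $0\le t\le T$. Corollary \ref{cor:reg} with $U=\emptyset$, and the compactness of $[0,T]$, give $\norm{u_t}_\infty\le C/t$. So $u$ is mild. If $\mu$ has no heavy atom, the same corollary shows that this holds for small $T$.

\emph{Part (ii).} Propositions \ref{prop:persist} and \ref{prop:atom} give the curve on a short interval, and show that it is locally unique. Suppose that it is defined on $[s,t_1)$ with $t_1<\infty$. It is bounded, by tightness. Each of its cluster points as $t\uparrow t_1$ is an atom of $u_{t_1}$ of mass at least $\sup_{t<t_1}u_t(\{X(t)\})$. There are finitely many such atoms and $X$ is continuous, so $X$ has a limit. We can then continue it from time $t_1$.

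\emph{Part (iii).} For $t>0$ let $Q(t)=\sum_jm_j^2\le M^2$. This is the $u_t\otimes u_t$-measure of the diagonal, so it is upper semicontinuous. By Proposition \ref{prop:persist}, $Q(t')\ge Q(t)$ for all $t'>t$ close to $t$. These two facts imply that $Q$ is non-decreasing. Let $\eps_0=\eps(1,M)$ be given by Proposition \ref{prop:atom}, and let
\[
\mathcal S=\{t>0:Q(t)-Q(t^-)\ge\eps_0\}.
\]
This set has at most $M^2/\eps_0$ elements.

Fix $t_0\notin\mathcal S$, and let $z_j$ be the atoms of $u_{t_0}$, with masses $m_j$. Given $\kappa>0$, choose $R$ such that the balls $B_{3R}(z_j)$ are disjoint and $u_{t_0}(\overline B_{3R}(z_j))<m_j+\kappa$. For $t$ near $t_0$ we have $u_t(B_{3R}(z_j))\le m_j+\kappa$ and $Q(t)>Q(t_0)-\eps_0$. By Corollary \ref{cor:reg}, all atoms of $u_t$ lie in the balls $B_R(z_j)$. Let $\hat m_j$ be the largest mass of an atom of $u_t$ in $B_R(z_j)$, or zero if there is none. Then $Q(t)\le\sum_j\hat m_j(m_j+\kappa)$, and so
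\[
\sum_jm_j(m_j-\hat m_j)\le\eps_0+M\kappa .
\]
Each term of this sum is at least $-m_j\kappa$. Hence $m_j-\hat m_j\le(\eps_0+2M\kappa)/8\pi$. For small $\kappa$, it follows that $u$ has an $\eps_0$-isolated atom in each $B_{3R}(z_j)$ on a time interval with $t_0$ in its interior. Proposition \ref{prop:atom} now gives all the assertions near $t_0$.

\emph{Part (iv).} Take $T$ so large that $\lambda_0=\int(1-2|x|^2/T)_+^2d\mu$ exceeds $\max(8\pi,M-\eps_1)$. For $t<T$ put $r(t)=\sqrt{(T-t)/2}$ and $\lambda(t)=\max_{x\in\R^2}\pair{u_t,\psi_{x,r(t)}}$. Then $\lambda$ is locally Lipschitz and $\lambda(0)\ge\lambda_0$. While $\lambda>\max(8\pi,M-\eps_1)$, the rescaling $\rho$ of $u_t$ about a maximizer satisfies the hypotheses of Lemma \ref{lem:mono}, because $\int\omega\,d\rho\le M-\lambda$. Since $4r\dot r=-1$, for almost every such $t$
\[
r^2\lambda'=\A(\rho,\psi)-\int_{B_1}|x|^2(1-|x|^2)\,d\rho\ge0 .
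\]
So $\lambda\ge\lambda_0$ on $[0,T)$. Letting $t\uparrow T$, we find that $u_T$ has an atom of mass at least $\lambda_0$. The remaining mass is less than $\eps_1<8\pi$, so there is no other atom.\qed

\appendix
\section{Appendix: Linear Estimates}\label{app}
\subsection{Proof of Lemma \ref{lem:interior}}
Let $\zeta$ be a space-time cut-off which vanishes near the parabolic boundary. Then
\[
(\partial_t-\Delta)(\zeta w)=(\partial_t\zeta+\Delta\zeta)w+\nabla\zeta\cdot(wv+J)-\nabla\cdot\big(2w\nabla\zeta+\zeta(wv+J)\big).
\]
By Duhamel's formula, a local bound in $L^\infty_tL^p_x$ improves to a local bound in $L_t^\infty L_x^q$ whenever $0\le1/p-1/q<1/2$. For $p=1$ the same holds for measures. Three such steps give a bound in $L^\infty$, and one more gives H\"older continuity.\qed

\subsection{Proof of Lemma \ref{lem:barrier}}
The curve $X$ need not be differentiable, so we smooth the powers of $|y|$, in the spirit of Lieberman's regularized distance \cite{Lieberman}. Extend $X$ by constants outside $[0,T]$, and let $X_r$ be its mollification in time at scale $r^2$. Then $|X_r-X|\le\eta_0r$ and $|\dot X_r|\lesssim\eta_0/r$. Fix a non-zero function $0\le\vartheta\in C_c^\infty((1,2))$. For $p\in\{1/2,3\}$ put
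\[
\Psi_p(t,x)=c_p\int_0^\infty\vartheta\Big(\frac{|x-X_r(t)|}r\Big)\frac{dr}{r^{1+p}},
\]
where $c_p$ is chosen so that the expression equals $|y|^{-p}$ when $X_r$ is replaced by $X$. Only values of $r$ comparable to $|y|$ contribute. Hence
\[
\nabla^j(\Psi_p-|y|^{-p})=O(\eta_0|y|^{-p-j})\quad(j\le2),\qquad\partial_t\Psi_p=O(\eta_0|y|^{-p-2}).
\]
It follows that $\Pp\Psi_p=\big(p(a-p)+O(\eta_0)\big)|y|^{-p-2}$. Since $a\ge4$ and $|y|^2\le t$ in $D$, for small $\eta_0$ we get
\[
\Pp\Psi_3>0,\qquad\Pp\big(t^{-3/4}\Psi_{1/2}\big)\ge\Big(\frac74-\frac34-O(\eta_0)\Big)t^{-3/4}|y|^{-5/2}\ge\frac12t^{-3/4}|y|^{-5/2}.
\]

For (i), let $Z=4\Lambda t^{-3/4}\Psi_{1/2}+\kappa\Psi_3$ with $\kappa>0$. Then $\Pp Z>|\Pp h|$ in $D$, and $Z>|h|$ on $\{|y|=\sqrt t\}$. Also $h/Z\to0$ uniformly as $y\to0$, and the sets $D\cap\{|y|\ge r\}$ are compact. If $\lambda=\sup h/Z>1$, the supremum is therefore attained at a point with $0<|y|<\sqrt t$. At that point $h-\lambda Z$ has a zero maximum, so $\Pp h\ge\lambda\Pp Z$, which is impossible. The same argument applies to $-h$. Letting $\kappa\to0$ proves (i).

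For (ii), let $\Psi=t^{-1}(2-|y|/\sqrt t)$, so that $1/t\le\Psi\le2/t$ in $D$. A direct computation gives $\Pp\Psi\ge(1+a-2-3\eta_0)\,t^{-3/2}|y|^{-1}>0$. We now repeat the comparison with $Z=\Lambda\Psi+\kappa\Psi_3$.\qed

\subsection{Proof of Lemma \ref{lem:rigid}}
In both cases the equation has the form $\partial_sW-\Delta W+\nabla\cdot(Wv+J)=0$. In case (a), $v=\alpha K$ and $J=0$. In case (b), $v=K*F_\alpha$ and $J=F_\alpha\,K*W$. In both cases $|v|\le\alpha/(2\pi|x|)$, because $F_\alpha$ is radial. In case (b), \eqref{vel} gives $|K*W|\le Cs^{-1/2}$. The decay of $G_\alpha$ and $\nabla G_\alpha$ then gives
\[
|J|\le C|x|^{-3},\qquad\int|x|^p|\nabla\cdot J|\,dx\le C_ps^{p/2-1}\quad(p\ge0).
\]
By \eqref{zerodata}, the extension of $W$ by zero to $s\le0$ solves the equation in $(-1,1)\times(\R^2\setminus\{0\})$, with $v$ and $J$ also extended by zero. Lemma \ref{lem:interior} shows that $W(s)\to0$ locally uniformly in $\R^2\setminus\{0\}$ as $s\to0$. Kato's inequality therefore gives, for $0\le\phi\in C_c^\infty(\R^2\setminus\{0\})$,
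\begin{equation}\label{Kato}
\int|W(s)|\phi\le\int_0^s\!\!\int\Big(|W|(\Delta\phi+v\cdot\nabla\phi)+|\nabla\cdot J|\,\phi\Big).
\end{equation}
We use $\phi=|x|^p\big(\chi(Lx)-1\big)\big(-\chi(x/L)\big)$, that is, $|x|^p$ cut off to the annulus $3/(4L)\le|x|\le L$, and we let $L\to\infty$.

In case (a), take $p=2$. We have $\Delta|x|^2+v\cdot\nabla|x|^2=4-\alpha/\pi\le0$. The terms produced by the cut-offs are bounded and supported in $\{|x|\le1/L\}\cup\{|x|\ge3L/4\}$. Their contribution to \eqref{Kato} tends to zero by dominated convergence. Hence $\int|x|^2|W(s)|\le0$, and $W\equiv0$.

In case (b), for $p\ge2$ we have $\Delta\phi+v\cdot\nabla\phi\le C_p|x|^{p-2}$ uniformly in $L$. Induction on even $p$ in \eqref{Kato} gives $\int|x|^p|W(s)|\le C_ps^{p/2}$. Together with $|W|\le C/s$, this shows that
\[
\widetilde W(\tau,\xi)=e^\tau W(e^\tau,e^{\tau/2}\xi)
\]
is bounded in $L^2(3)$ for $\tau\le0$. Taking $\phi=\chi(\cdot/L)$ in \eqref{zerodata} shows that it has mean zero. It solves the linear equation of Proposition \ref{prop:BM}(ii), whose solutions bounded in $L^2(3)$ are unique by Duhamel's formula and Gr\"onwall's inequality. Thus $\widetilde W(\tau)=\mathcal T_\alpha(\tau-\tau')\widetilde W(\tau')$ for $\tau'<\tau\le0$. Letting $\tau'\to-\infty$ gives $\widetilde W\equiv0$.\qed

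\end{document}
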